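# Unirationality from a Single Rational Point

Claude

*Autonomous unpublished manuscript*

**Abstract.** A smooth quadric, or a smooth cubic of dimension at least two, is unirational as soon as it has a rational point. We prove the same for smooth complete intersections of any multidegree, provided that the dimension is large compared with the degrees. The ground field is any field whose characteristic is zero or exceeds the degrees. The variety need not contain a line over this field.

## Introduction

A variety over a field $K$ is *unirational* if it is dominated by a projective space through a rational map defined over $K$. It is an old question whether a smooth projective variety which is unirational over $\bar K$, and which has a $K$-point, is unirational over $K$. We answer it for complete intersections of small multidegree.

The answer is positive for quadrics, by projection from the point. It is positive for cubic hypersurfaces by work of B. Segre, Yu. Manin and J. Kollár (see [12]); for intersections of two quadrics see [8]. In higher degree, the constructions of U. Morin [15] and A. Predonzan [17] and their refinements [16], [9], [2], [7] start from a linear subspace of the variety. Over a non-closed field there may be no such subspace. For instance, a real hypersurface whose real points form an oval contains no real line. A. Massarenti [14] treats several special classes of quartics and quintics. A. Bik, J. Draisma and A. Snowden [4] prove that rational points are dense on intersections of high strength, under a hypothesis on diagonal equations over the field. We show that one point is enough (a more precise statement is (5.3)).

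**Theorem 0.1.** *For integers $1\le d_1\le\dots\le d_r$ there is an integer $N$ with the following property. Let $K$ be a field of characteristic zero or greater than $d_r$. Let $X\subset\mathbf P^n_K$ be a smooth complete intersection of multidegree $(d_1,\dots,d_r)$ with $n\ge N$. Then $X$ is unirational over $K$ if and only if $X(K)\ne\emptyset$.*

As far as I know, even the existence of a second rational point was open for quartic hypersurfaces over a general field. One cannot ask for stable rationality, which fails for very general complex hypersurfaces of degree at least four in all dimensions ([10], [6]). Our $N$ comes from a nested recursion, and is far larger than the bounds known over algebraically closed fields.

A theorem of Kollár [11] gives rational curves through every rational point of a smooth projective rationally connected variety over a local field of characteristic zero. His proof smooths a reducible curve by the implicit function theorem, which is not available over a general field. We deduce (0.1) from a version of this result which needs no such tool (see (5.1)).

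**Proposition 0.2.** *In the situation of (0.1), let $K$ be infinite and $x\in X(K)$. A general $K$-rational tangent direction at $x$ is the direction at $0$ of a $K$-morphism $\mathbf P^1\to X$ which sends $0$ to $x$.*

The method is as follows. Over $K((\delta))$ there is a rational curve through the point, given by a vector of polynomials in $t$. We approximate its lower coefficients by polynomials in $\delta$, and regard the leading coefficient as an unknown. If we ask only for contact of maximal order with $X$ at $t=0$, the equations for this unknown have smaller degree. Induction solves them over $K$. The resulting curve lies on all but one of the hypersurfaces that define $X$. A second induction deforms it so that it meets the last hypersurface in one further point, and this point traces out a rational curve on $X$.

Section 1 introduces the rank of a system of forms. We construct the curve over $K((\delta))$ in Section 2 and carry out the induction in Section 3. This requires the point to be in good position; Section 4 supplies the means to remove that restriction. The results above are proved in Section 5.

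## 1. Preliminaries on Rank

We fix an integer $d\ge1$. Unless otherwise stated, $K$ is an infinite field in which $d!$ is invertible, and $V$ is a finite-dimensional $K$-vector space. Dimensions of algebraic sets are computed over $\bar K$.

**Definition 1.1.** A *system* is a finite indexed family $\Psi=(\psi_1,\dots,\psi_k)$ of forms on $V$, of assigned degrees $d_i$ with $1\le d_i\le d$. For a form $g$, let $b(g)$ be the codimension in $V$ of the locus $dg=0$. Thus $b(0)=0$, and we put $b(g)=\infty$ if $g$ is a non-zero linear form. The *rank* $\operatorname{rk}\Psi$ is the minimum of $b(g)$, where $g$ runs over the non-trivial $\bar K$-linear combinations of members of equal degree.

**Remark 1.2.** The rank does not decrease on passing to a subsystem. It is unchanged by field extension, and by an invertible linear substitution among members of equal degree. In an algebraic family of systems the condition $\operatorname{rk}\ge\rho$ is open. Indeed, the dimension of a cone is upper semicontinuous, and the combinations $g$ are parametrised by projective spaces.

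**Definition 1.3.** Let $\mathbf u=(u_1,\dots,u_m)$ be a list of vectors. The *polars* $\psi_{i,\alpha}$ are the forms of degree $d_i-|\alpha|$ defined by

$$\psi_i\Big(\sum_j\lambda_ju_j+w\Big)=\psi_i\Big(\sum_j\lambda_ju_j\Big)+\sum_{|\alpha|<d_i}\lambda^\alpha\,\psi_{i,\alpha}(w).$$

They form a system $\Psi_{\mathbf u}$, which contains $\Psi$ since $\psi_{i,0}=\psi_i$. For a further vector $v$ we have $(\Psi_{\mathbf u})_v=\Psi_{\mathbf u,v}$.

For a single vector $p$, the members of $\Psi_p$ are the homogeneous components $\psi_i^{(j)}(w)$ of $\psi_i(p+w)$, for $1\le j\le d_i$.

**Lemma 1.4.** *Let $\Psi$ have $k$ members and rank at least $\rho\ge1$.*

1. *The locus where $d\psi_1,\dots,d\psi_k$ are linearly dependent has codimension greater than $\rho-k$.*
2. *For $\rho'\ge1$, the closed set of $v\in V$ with $\operatorname{rk}\Psi_v<\rho'$ has codimension greater than $\rho-\rho'-k$. In particular, $\operatorname{rk}\Psi_v\ge\rho-k$ for general $v$.*

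*Proof.* Consider polynomials of degree at most $\ell$, where $\ell\ge1$. The dimension of their zero set is at most that of the cone defined by their parts of degree $\ell$. One sees this by intersecting with the hyperplane at infinity. Put $n=\dim V$.

(1) Fix $\lambda\ne0$. Let $D$ be the largest $d_i$ with $\lambda_i\ne0$, and put $h=\sum_{d_i=D}\lambda_i\psi_i$. The locus $\sum\lambda_i\,d\psi_i=0$ is empty if $D=1$. Otherwise its dimension is at most $n-b(h)\le n-\rho$. Now let $\lambda$ vary in $\mathbf P^{k-1}$.

(2) Up to rescaling the coefficients, a combination of the members of $\Psi_v$ of degree $e$ has the form
$$g_{\lambda,v}=\sum_{d_i\ge e}\lambda_i\,\partial_v^{\,d_i-e}\psi_i .$$
Fix $\lambda\neq0$, define $D$ and $h$ as before, and let $C_\lambda\subset V\times V$ be the set of $(v,x)$ with $dg_{\lambda,v}(x)=0$. It is empty if $D=1$. Otherwise its dimension is at most that of the cone
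$$\{(v,x): d(\partial_v^{\,D-e}h)(x)=0\}.$$
Following Birch [5], we intersect this cone with the diagonal. The intersection is the locus $dh=0$, so $\dim C_\lambda\le2n-\rho$. Hence the vectors $v$ with $b(g_{\lambda,v})<\rho'$ form a set of dimension less than $n-\rho+\rho'$. Letting $e$ and $\lambda$ vary gives the result. ∎

**Lemma 1.5.** *Suppose that $\Psi$ has a non-linear member. Put $R=\sum d_i$ and assume that $\operatorname{rk}\Psi_p>2R$. Let $W\subset V$ be a general subspace of dimension $R+1$. Then there are a separable extension $L/K$ of degree at most $\prod d_i!$ and a vector $a^0\in W\otimes L$ such that the $R$ forms $\psi_i^{(j)}|_W$ vanish at $a^0$ and have independent differentials there.*

*Proof.* We have $\dim V>2R$. By (1.4)(1), the zero scheme of $\Psi_p$ in $\mathbf P(V)$ is a generically smooth complete intersection of codimension $R$. Its degree is $\prod d_i!$. By Bertini's theorem it meets $\mathbf P(W)$ in a finite étale scheme. Take a closed point of this scheme. ∎

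## 2. Curves over Power Series

In this section we fix the following data:

- a system $\Psi$ with at most $k$ members, whose largest degree is $d\ge2$;
- a vector $p\in V$;
- polynomials $c_i\in K[\eta]$ of degree at most $M$, where $M\ge2$, such that $c_i(0)=\psi_i(p)$.

We study the variety $\Psi(z)=c(\eta)$ near its point $(\eta,z)=(0,p)$. A quantity is *bounded* if it has an upper bound depending only on $d$, $k$ and $M$. We assume that $\operatorname{rk}\Psi_p>2dk$.

Choose general vectors $b_0,\dots,b_R$. Let $W$ be their span, and let $L$ and $a^0$ be as in (1.5). Write $L=K[t]/(\mu)$, with $\mu$ monic and $\mu(0)\ne0$, and put
$$P=\mu^M,\qquad e=\deg P .$$
Then $e\ge2$ is bounded. Choose further general vectors $g_1,\dots,g_{e-1}$ and $w_0$. Let $\Lambda=(\psi_{i,\alpha})$ be the system of polars of $\Psi$ with respect to the list
$$(p,\ b_0,\dots,b_R,\ g_1,\dots,g_{e-1}).$$
It has a bounded number of members. By (1.2) and repeated use of (1.4)(2), there is a bounded $\kappa$ such that

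$$\operatorname{rk}\Lambda_{w_0}\ \ge\ \operatorname{rk}\Psi_p-\kappa. \tag{2.1}$$

Let $\delta$ be an indeterminate. For a $W$-valued polynomial $a=a_0+a_1t+\dots+a_{e-1}t^{e-1}$, put
$$u=P\,p+\delta\,t\,a+\delta^2\sum_{l=1}^{e-1}t^l g_l .$$
This is a linear combination of the listed vectors, and we write $u^\alpha$ for the corresponding monomial in its coefficients. Note that the coefficient of $p$ is $P$, and that of $g_l$ is $\delta^2t^l$. For a family of scalars $y=(y_{i,\alpha})$, indexed like $\Lambda$, put

$$E_i(a,y)=\psi_i(u)+\sum_{|\alpha|<d_i}u^\alpha\,t^{e(d_i-|\alpha|)}\,y_{i,\alpha}-P^{d_i}\,c_i(\delta^2t/\mu). \tag{2.2}$$

This is a polynomial in $t$ of degree at most $d_ie$, and it vanishes at $t=0$. If $y=\Lambda(w)$ for a vector $w$, then

$$E_i(a,\Lambda(w))=P^{d_i}\big(\psi_i(z)-c_i(\eta)\big),\qquad\text{where } z=\frac{u+t^ew}{P},\quad \eta=\frac{\delta^2t}{\mu}. \tag{2.3}$$

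Put $y^0=\Lambda(\delta^2w_0)$. The next lemma is an explicit form of Kollár's smoothing of a comb with conjugate teeth [11].

**Lemma 2.4.** *There is an $a$, with coefficients $a_l\in W[[\delta]]$, such that $E_i(a,y^0)=0$ for all $i$.*

*Proof.* Put $h=\sum_l t^lg_l+t^ew_0$. Expanding (2.3) at $p$ gives
$$E_i(a,y^0)=\sum_{j=1}^{d_i}\delta^jP^{d_i-j}\,\psi_i^{(j)}(ta+\delta h)\ -\ \delta^2P^{d_i-1}C_i ,$$
where $\delta^2C_i=P\cdot\big(c_i(\delta^2t/\mu)-c_i(0)\big)$. Since $P=\mu^M$, we have $C_i\in K[\delta,t]$.

Write $E_i(a,y^0)$ in base $P$, with digits of degree less than $e$ in $t$. For $1\le j\le d_i$, the digit of $P^{d_i-j}$ is divisible by $\delta^j$. Call the quotient $D_{ij}(a,\delta)$. Then
$$D_{ij}(a,0)=t^j\psi_i^{(j)}(a)\quad\text{in } A=K[t]/(P).$$

Identify the space of all $a$ with $W\otimes A$. As $\mu$ is separable, $A$ contains a copy of $L$, so we may regard $a^0$ as an element of $W\otimes A$. Also, $t$ is a unit of $A$. By (1.5), the map $(D_{ij}(\,\cdot\,,0)):W\otimes A\to A^R$ vanishes at $a^0$ and has surjective differential there. Hensel's lemma gives a solution $a$ of all the equations $D_{ij}(a,\delta)=0$ over $K[[\delta]]$.

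For this $a$, the polynomial $E_i(a,y^0)$ is divisible by $P^{d_i}$. Its degree is at most $d_ie$, so it is a scalar multiple of $P^{d_i}$. It vanishes at $t=0$ while $P$ does not, so it is zero. ∎

We can replace the power series by polynomials if we no longer insist that $y$ be a value of $\Lambda$.

**Lemma 2.5.** *There are an $a$ with coefficients in $W[\delta]$, and polynomials $c'_{i,\alpha}\in K[\delta]$ of bounded degree, such that $c'(0)=\Lambda(w_0)$ and*
$$E_i(a,y)=0\ \text{ for all } i,\qquad\text{where } y_{i,\alpha}=\delta^{2(d_i-|\alpha|)}\,c'_{i,\alpha}(\delta).$$

*Proof.* Put $\nu=2d+2$ and truncate the solution in (2.4) modulo $\delta^\nu$. Since $a$ enters only through $\delta a$, we then have
$$E_i(a,y^0)\equiv0 \pmod{\delta^{\nu+1}}.$$

For $1\le l\le e-1$, the coefficient of $t^l$ in $E_i$ has the form
$$\delta\,P(0)^{d_i-1}\,\psi_i^{(1)}(a_{l-1})+(\text{a polynomial in }\delta,a_0,\dots,a_{l-2}).$$
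The linear forms $\psi_i^{(1)}$ are independent on $W$, by (1.5). So we can make these coefficients vanish, for $l=1,\dots,e-1$ in turn, by adding an element of $\delta^\nu W[\delta]$ to $a_{l-1}$. The congruence is preserved. There are only $e-1$ steps, so the degrees in $\delta$ remain bounded. Now $E_i(a,y^0)$ is divisible by $t^e\delta^{\nu+1}$.

It remains to change $y$. Among the multipliers of the $y_{i,\alpha}$ in (2.2) are
$$t^{je}P^{d_i-j}\quad(1\le j\le d_i),\qquad\quad \delta^2\,t^{je+l}P^{d_i-j-1}\quad(1\le j<d_i,\ 1\le l<e).$$
They belong to the monomials in the coefficient of $p$ alone, and to those which also contain the coefficient of one $g_l$ once. They have degree at most $d_ie$ in $t$. Their orders at $t=0$ are $e,e+1,\dots,d_ie$, each occurring once. After removing the factors $\delta^2$, they therefore form a $K$-basis of the polynomials of degree at most $d_ie$ that are divisible by $t^e$.

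Hence the equations $E_i(a,y)=0$ have a solution $y$ over $K[\delta]$, of bounded degree, with $y\equiv y^0\pmod{\delta^{2d+1}}$. Since $y^0_{i,\alpha}=\delta^{2(d_i-|\alpha|)}\psi_{i,\alpha}(w_0)$, this $y$ has the required form. ∎

## 3. Curves over the Ground Field

We now prove the main step. The parameter $\eta$ is needed for the induction, in which $\delta$ takes its place. We remove the equations of top degree one at a time, as in Leep and Schmidt [13]. The last step takes the residual point of a highly tangent curve, as Cheng [7] does with lines.

**Theorem 3.1.** *Given $d$, $k$ and $M$, there is an integer $\rho(d,k,M)\ge1$, independent of $K$ and $V$, with the following property. Let $\Psi$ be a system with at most $k$ members, and let $p\in V$ satisfy $\operatorname{rk}\Psi_p\ge\rho(d,k,M)$. Let $c_i\in K[\eta]$ have degree at most $M$, with $c(0)=\Psi(p)$. Then there are $\eta(\tau)\in K(\tau)$ and $z(\tau)\in V\otimes K(\tau)$, both regular at $0$, such that*
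$$\Psi(z(\tau))=c(\eta(\tau)),\qquad z(0)=p,\qquad\eta(0)=0,\qquad\eta'(0)\ne0 .$$

*Proof.* Let $s$ be the number of members of degree $d$. We use lexicographic induction on $(d,s)$, proving the statement for all $k$ and $M$ at each stage.

If $d=1$, then $\Psi$ is a surjective linear map. We take $\eta=\tau$ and lift $c(\tau)-c(0)$ by a linear section. If $d\geq 2$ and $s=0$, we may lower $d$. So suppose that $d\ge2$, and that the members of degree $d$ are $\psi_1,\dots,\psi_s$ with $s\ge1$. We may assume $M\ge2$, and we use the notation of Section 2. Fix $a$, $c'$ and $y$ as in (2.5).

We shall apply the induction hypothesis twice, each time to a subsystem of $\Lambda$ with fewer than $s$ members of degree $d$, and to polynomials of bounded degree. As $\Lambda$ has a bounded number of members, one bounded threshold $\rho_1$ serves for both applications. By (2.1), if $\operatorname{rk}\Psi_p$ exceeds a bounded number, then $\operatorname{rk}\Lambda_{w_0}\ge\rho_1$.

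*First application.* Let $\Lambda^-$ be obtained from $\Lambda$ by omitting $\psi_1,\dots,\psi_s$. All its members have degree less than $d$. Apply the induction hypothesis to $\Lambda^-$, the vector $w_0$ and the corresponding components of $c'$. We obtain a rational curve $(\delta(\tau),w(\tau))$ through $(0,w_0)$ on which $\delta$ is not constant.

Since $K$ is infinite, (1.2) provides a $\tau_0\in K$ at which this curve is defined and such that
$$\delta_0=\delta(\tau_0)\ne0,\qquad \operatorname{rk}\Lambda_{w(\tau_0)}\ge\rho_1 .$$
Put $w_1=\delta_0^2\,w(\tau_0)$. Then $\operatorname{rk}\Lambda_{w_1}\ge\rho_1$. By homogeneity, $\psi_{i,\alpha}(w_1)=y_{i,\alpha}(\delta_0)$ for every member of $\Lambda^-$.

From now on we set $\delta=\delta_0$. The only entries of $\Lambda(w_1)$ that can differ from those of $y$ have $\alpha=0$ and $i\le s$. Their multiplier in (2.2) is $t^{de}$. Thus
$$E_i(a,\Lambda(w_1))=\beta_i\,t^{de}\quad(i\le s),\qquad E_i(a,\Lambda(w_1))=0\quad(i>s)$$
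for some $\beta\in K^s$.

If $\beta=0$, then (2.3) with $w=w_1$ and $t=\tau$ is the required curve. Otherwise, we apply one element of $\mathrm{GL}_s(K)$ to both $(\psi_1,\dots,\psi_s)$ and $(c_1,\dots,c_s)$. The polars and the $E_i$ transform in the same way, and no rank changes. So we may assume that $\beta=(1,0,\dots,0)$.

*Second application.* Let $\Lambda'$ be obtained from $\Lambda$ by omitting only $\psi_1$. It has $s-1$ members of degree $d$. Let $\chi$ be its member $\partial_{g_{e-1}}\psi_1$. The multiplier of the corresponding entry of $y$ in $E_1$ is $\delta_0^2\,t^{de-1}$. Consider the following equations in $(\sigma,w)$:
$$\chi(w)=\chi(w_1)+\delta_0^{-2}\sigma,\qquad \varphi(w)=\varphi(w_1)\ \text{ for the other members }\varphi\text{ of }\Lambda'.$$
By induction they have a solution $(\sigma(\tau),\tilde w(\tau))$ over $K(\tau)$ which passes through $(0,w_1)$ at $\tau=0$, with $\sigma'(0)\ne0$. Put
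$$B(\tau)=1+\psi_1(\tilde w(\tau))-\psi_1(w_1),$$
so that $B(0)=1$. By (2.2),
$$E_1(a,\Lambda(\tilde w))=t^{de-1}(\sigma+Bt),\qquad E_i(a,\Lambda(\tilde w))=0\quad(i>1).$$

All of these vanish at $t=t(\tau)=-\sigma(\tau)/B(\tau)$, a function with a simple zero at $\tau=0$. By (2.3), the functions
$$z(\tau)=\frac{u(t(\tau))+t(\tau)^e\,\tilde w(\tau)}{P(t(\tau))},\qquad \eta(\tau)=\frac{\delta_0^2\,t(\tau)}{\mu(t(\tau))}$$
satisfy $\Psi(z)=c(\eta)$. They are regular at $0$ because $\mu(0)\ne0$. Finally, $z(0)=p$ and $\eta$ has a simple zero at $0$. ∎

## 4. The Method of Ananyan and Hochster

The polars at a given point need not have large rank, even on a smooth hypersurface. We deal with this by expressing them through a system of large rank, following [1]. We need to do so over $K$ itself, and for this we use an argument of Bik, Draisma and Eggermont [3].

**Lemma 4.1.** *Let $\Psi$ be a system with $k$ members and $\operatorname{rk}\Psi<m$. Then, for some $e$, a non-trivial $K$-linear combination of the members of degree $e$ is a polynomial over $K$ in at most $k\binom{m+d}{d}$ forms over $K$, each of positive degree less than $e$.*

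*Proof.* Let $g$ be a non-trivial $\bar K$-combination with $b(g)<m$. Let $e$ be its degree, and let $\psi_1,\dots,\psi_s$ be the members of that degree. If $e=1$, they are linearly dependent and there is nothing to prove. So let $e\ge2$.

For every linear map $A:\bar K^m\to V\otimes\bar K$, the form $g\circ A$ has a non-zero critical point. A general form of degree $e$ in $m$ variables has none. So the morphism
$$A\longmapsto(\psi_1\circ A,\dots,\psi_s\circ A)$$
is not dominant. The closure $Y$ of its image is geometrically integral. Hence some $K$-rational $A_0$ maps to a smooth point of $Y$, and there is a polynomial $\Theta$ over $K$ which vanishes on $Y$ and has non-zero differential $\theta$ at that point.

The $e$-th powers of linear forms span the forms of degree $e$. So we can choose a linear form $\ell$ on $K^m$ such that the numbers
$$\gamma_i=\theta(0,\dots,\ell^e,\dots,0)\qquad(\ell^e\text{ in the $i$-th place})$$
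are not all zero. For $z\in V$ put $A_t(x)=A_0(x)+t\,\ell(x)z$. The coefficient of $t^e$ in $\psi_i\circ A_t$ is $\psi_i(z)\,\ell^e$. For $0<j<e$, the coefficient of $t^j$ depends on $z$ only through the polars of $\psi_i$ of degree $j$ with respect to the columns of $A_0$.

Now take the coefficient of $t^e$ in the identity $\Theta(\psi_1\circ A_t,\dots,\psi_s\circ A_t)=0$. It expresses $\sum\gamma_i\psi_i$ as a polynomial in these polars. ∎

**Proposition 4.2.** *Given $d$, $r$ and a function $T:\mathbf N\to\mathbf N$, there is an integer $\rho$, independent of $K$ and $V$, with the following property. Let $F$ be a system with $r$ members and rank at least $\rho$. Let $G$ be any system with at most $rd$ members. Then there is a system $\Psi$, containing $F$ as a subsystem, such that*

1. *every member of $G$ lies in the algebra $K[\Psi]$;*
2. *$\operatorname{rk}\Psi\ge T(k)$, where $k$ is the number of members of $\Psi$.*

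*Proof.* Start with $\Psi=(F,G)$. If (2) fails, (4.1) gives a combination $h$ which is a polynomial in at most $C=k\binom{T(k)+d}{d}$ forms of smaller degree. The differential $dh$ vanishes wherever all these forms do, so $b(h)\le C$. If $\operatorname{rk}F>C$, then $h$ involves a member outside $F$. We replace that member by the forms of smaller degree. This preserves (1), and we repeat the process.

Record the numbers of members of degrees $d,d-1,\dots,1$. This sequence decreases lexicographically at each step, and each sequence has only finitely many possible successors. By König's lemma, only finitely many sequences can arise for the given $d$, $r$ and $T$. So the process stops, and it suffices to take $\rho$ larger than all the numbers $C$ which can occur. ∎

## 5. Unirationality

We first treat affine varieties. The *leading form* of a polynomial is its homogeneous part of top degree.

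**Proposition 5.1.** *Given $d$ and $r$, there is an integer $\rho_0(d,r)$, independent of $K$ and $V$, with the following property. Let $f_1,\dots,f_r$ be non-constant polynomials of degree at most $d$ on $V$, whose leading forms have rank at least $\rho_0(d,r)$. Let $Z$ be their zero scheme, and let $p\in Z(K)$ be a point where the $df_i$ are independent. Then, for every $K$-rational $v$ in a dense open subset of $T_pZ$, there is a rational map $x:\mathbf A^1\dashrightarrow Z$ over $K$, regular at $0$, with $x(0)=p$ and $x'(0)=v$.*

*Proof.* Translate $p$ to the origin. Let $F=(F_i)$ be the system of leading forms. Let $G$ consist of the other homogeneous components of the $f_i$ of positive degree. Take $\rho_0(d,r)$ to be the number given by (4.2) for the function
$$T(k)=\rho(d,k,d^2)+2k ,$$
and let $\Psi$ be the resulting system, with $k\ge r$ members. Then
$$f_i=F_i+H_i(\Psi).$$
Here $H_i$ is a polynomial in variables $Y_\psi$ of weight $\deg\psi$, and all its monomials have weight less than $\deg F_i$.

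The space $T_pZ$ has codimension $r\leq k$ in $V$. By (1.4)(2), we therefore have $\operatorname{rk}\Psi_v\ge\rho(d,k,d^2)$ for $v$ in a dense open subset of $T_pZ$. Fix such a $v$.

Since $Z$ is smooth at the origin, it has a formal arc $\hat x(\eta)=\eta v+\cdots$ over $K$. The power series $\hat Y_\psi=\psi(\hat x(\eta))$ satisfy the equations
$$Y_{F_i}=-H_i(Y)\qquad(1\le i\le r).$$
For $\psi$ outside $F$, let $Y_\psi$ be the truncation of $\hat Y_\psi$ modulo $\eta^{d+1}$. Then define the $Y_{F_i}$ by these equations, in order of increasing degree. By induction on the degree we have, for every member $\psi$ of $\Psi$,
$$Y_\psi\equiv\hat Y_\psi\pmod{\eta^{d+1}},\qquad \deg_\eta Y_\psi\le d\cdot\deg\psi .$$
Hence $Y_\psi=\eta^{\deg\psi}c_\psi(\eta)$, where $c_\psi$ is a polynomial of degree at most $d^2$ with $c_\psi(0)=\psi(v)$.

Theorem (3.1) gives a curve $(\eta(\tau),z(\tau))$ through $(0,v)$ with $\Psi(z)=c(\eta)$. After rescaling $\tau$ we may assume that $\eta'(0)=1$. Put $x=\eta z$. Then $\Psi(x)=Y(\eta)$, and so $f_i(x)=0$ for all $i$. Moreover, $x(0)=0$ and $x'(0)=v$. ∎

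**Theorem 5.2.** *In the situation of (5.1), the irreducible component of $Z$ through $p$ is the target of a dominant, generically étale rational map from an affine space over $K$.*

*Proof.* Let $Z^\circ$ be the open subset of this component on which the $df_i$ are independent. We construct, for $m=0,\dots,\dim Z^\circ$, a rational map $\phi_m:\mathbf A^m\dashrightarrow Z^\circ$ whose differential has generic rank $m$. For $m=0$ we take the point $p$.

Suppose that $\phi_m$ is given and $m<\dim Z^\circ$. Regard it as a point $q$ of $Z^\circ$ over $K'=K(s_1,\dots,s_m)$. The rank of the leading forms is the same over $K'$, so (5.1) applies to $q$. We may choose $v\in T_qZ$ outside the span of the vectors $\partial q/\partial s_j$. The resulting curve over $K'$ is a rational map $\phi_{m+1}$ over $K$ in the variables $s_1,\dots,s_m,\tau$. It is regular at the generic point of the hyperplane $\tau=0$ and sends that point into $Z^\circ$. Its differential has rank $m+1$ there, and hence generically. ∎

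For a projective variety $X$, let $\operatorname{Sing}X$ be the locus where it is not smooth, with the convention $\dim\emptyset=-1$.

**Theorem 5.3.** *Let $K$ be any field, finite or infinite, in which $d!$ is invertible. Let $X\subset\mathbf P^n_K$ be a complete intersection of $r$ hypersurfaces of degree at most $d$, such that*
$$\dim X-\dim\operatorname{Sing}X\ \ge\ \max\{2,\rho_0(d,r)\}.$$
*If $X$ has a smooth $K$-point, then $X$ is unirational over $K$.*

*Proof.* First, $X$ is geometrically normal and connected, hence geometrically integral.

Let $F$ be the system of equations of $X$. Its linear members are independent. Let $g$ be a non-trivial combination of members of equal degree at least two. The locus $dg=0$ in $\mathbf P^n$ meets $X$ only in $\operatorname{Sing}X$, so its dimension is at most $\dim\operatorname{Sing}X+r$. Thus
$$\operatorname{rk}F\ge\dim X-\dim\operatorname{Sing}X\geq\rho_0(d,r).$$

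If $K$ is infinite, we apply (5.2) to the affine cone over $X$. If $K$ is finite, we apply it over $K(s)$. A dominant map $\mathbf A^m\dashrightarrow X$ over $K(s)$ gives a dominant map $\mathbf A^{m+1}\dashrightarrow X$ over $K$. ∎

This proves one implication of (0.1); the other is the Lang–Nishimura lemma. Proposition (0.2) is (5.1) applied to the cone over $X$. We note some consequences.

**Corollary 5.4.** *In the situation of (0.1), let $K$ be infinite.*

1. *The set $X(K)$ is either empty or Zariski dense.*
2. *$X$ becomes unirational over an extension of $K$ of degree at most $d_1\cdots d_r$.*
3. *$X$ becomes unirational over its own function field $K(X)$.*

*Proof.* Statement (1) is immediate from (0.1). For (2), apply (0.1) over the residue field of a point in a zero-dimensional linear section of $X$. For (3), use the generic point. ∎
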